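\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\q{\mathbb Q}
\def\z{\mathbb Z}
\def\qb{\overline{\mathbb Q}}
\def\gp{\mathfrak p}
\def\gh{\mathfrak h}
\def\gm{\mathfrak m}
\def\gn{\mathfrak n}
\def\gl{\mathfrak l}
\def\gt{\mathfrak t}
\def\gz{\mathfrak z}
\def\gi{\mathfrak i}
\def\gg{\mathfrak g}
\def\mt{\mathfrak{mt}}
\def\spp{\mathfrak{sp}}
\def\sll{\mathfrak{sl}}
\def\su{\mathfrak{su}}
\def\End{\operatorname{End}}
\def\Sym{\operatorname{Sym}}
\def\Sp{\operatorname{Sp}}
\def\Spec{\operatorname{Spec}}
\def\Frac{\operatorname{Frac}}
\def\Lie{\operatorname{Lie}}
\def\wt{\widetilde}

\title[Deformation of algebraic classes]{Deformation of algebraic classes on abelian schemes in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

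\begin{document}

\begin{abstract}
We prove a form of Deligne's principle B for abelian schemes over $\overline{\mathbb F}_p$, in all codimensions and for all Newton polygons. If an algebraic class on one fibre is horizontal for one prime $\ell\neq p$, then it is horizontal for every prime, including $p$. Its transport to any other fibre is a combination of horizontal cycles with coefficients algebraic over $\q$. It follows that such a family has a Mumford--Tate Lie algebra which depends neither on $\ell$ nor on the base point.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{De2} Deligne proves that Hodge classes on abelian varieties are absolute. The argument rests on his principle B: a flat section of the cohomology of a connected family which is an absolute Hodge class at one point is one at every point. This is what gives arithmetic meaning to constructions from Hodge theory. Satake's embeddings of the complex ball into Siegel space are a good example. B\"ultel \cite{Bu1} writes them as twisted exterior powers
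\begin{equation}
\label{satake}
V^{(j)}\cong(V^{(0)})^{\otimes 1-j}\otimes{\bigwedge}^jV^{(1)}
\end{equation}
of Hodge structures over a $CM$ field, and he extends the resulting abelian schemes over the ordinary locus modulo $p$. In general no algebraic cycle is known to induce \eqref{satake}, and yet it is present in all cohomology theories at once.

In characteristic $p$ there is no Hodge theory to supply such tensors, and there are many more families. Their monodromy can be exceptional or non-minuscule \cite{Bu2,Bu3}, so their invariant tensors are in general not those of a Shimura variety. The closed fibres, however, are now well understood. By OpenAI's proof of the Hodge conjecture for $CM$ abelian varieties \cite{O1} and by Milne's theorems \cite{Mi1,Mi2}, the Tate classes on an abelian variety over $k=\overline{\mathbb F}_p$ are spanned by algebraic cycles. So each closed fibre has a rational structure on its Tate classes, and the question is how these structures behave in a family.

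Let $A$ be an abelian scheme over a normal connected $k$-variety $X$, let $x\in X(k)$, and let $z$ be an algebraic cycle with rational coefficients on $A_x$. For a prime $w$ call $z$ \emph{$w$-horizontal} if its $w$-adic class (its crystalline class if $w=p$) is killed by the Lie algebra of the geometric monodromy group. This means that the class extends to a flat section over a finite cover of $X$. Our result is the following.
\begin{enumerate}
\item[(I)] If $z$ is $\ell$-horizontal for one prime $\ell\neq p$, then it is $w$-horizontal for every prime $w$, including $w=p$.
\item[(II)] In that case the $\ell$-adic parallel transport of $z$ to any $y\in X(k)$ is a linear combination of horizontal cycles on $A_y$, with coefficients algebraic over $\q$.
\item[(III)] The smallest Lie algebra of motives which contains the $\ell$-adic monodromy algebra at $x$ is independent of $\ell$, and it varies flatly with $x$ in every realization.
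\end{enumerate}
There is no condition on $p$, on the codimension, or on the Newton polygon. By (II), two horizontal cycles of complementary dimension on \emph{different} fibres have an algebraic intersection number. The Lie algebra in (III) plays the part of the derived Mumford--Tate algebra.

These statements are predicted by the Tate conjecture over function fields, which is open for abelian varieties. For divisors they follow from the theorems of Zarhin, Mori and de Jong on homomorphisms \cite{MB,dJ3}; see also Morrow \cite{Mo}. Andr\'e's deformation principle for motivated cycles \cite{An} holds in characteristic $p$, but with a field of coefficients which is not known to be algebraic over $\q$. For ordinary families, canonical lifts give a Mumford--Tate group, which is studied by Jiang \cite{Ji}. Broe and Jiang \cite{BJ} prove the Tate conjecture for abelian fourfolds, and they explain why that definition does not extend beyond the ordinary case.

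We do not prove that the monodromy algebra equals the algebra in (III), which would be the Mumford--Tate conjecture in characteristic $p$. Nor do we prove that the coefficients in (II) can be taken in $\q$. Our proof uses \cite{O1} and the theorem of \cite{O2} on the specialization of Hodge classes.

The idea is to place $X$ in a family which is stable under the Hecke operators of the stabilizer $H$ of $z$, and whose monodromy still lies in $H$. Such a family need not come from characteristic zero. We obtain it from an algebraization theorem, proved by counting sections in a tower of covers as in the weak Lefschetz theorems of Nori and Napier--Ramachandran \cite{No,NR}. To apply it we join $x$ to a point with small slopes by a chain of families of type $A_1$. These are built by a variant of \eqref{satake}. The use of large $CM$ fields and of several signatures for one family modulo $p$ goes back to \cite{De1,Bu2}; compare \cite{XZ}. The search for finite Hecke orbits follows Chai and Oort \cite{Ch,Oo}.

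The paper is organised as follows. Section~\ref{prelim} states the known results that we use. In section~\ref{tensor} we construct tensor products of abelian schemes. Section~\ref{hecke} contains the algebraization theorem, and section~\ref{lower} the reduction to small slopes. The statements (I)--(III) are proved in section~\ref{main}.

\section{Motives and monodromy}
\label{prelim}

Throughout, $\ell\neq p$ is a prime and $w$ is an arbitrary prime. Varieties are reduced schemes of finite type over $k$, and their points are closed points. Curves are smooth and connected. Homomorphisms of abelian schemes are taken up to isogeny.

\subsection{Closed fibres}
By a motive we mean an object of the tensor category generated by abelian varieties over $k$, with algebraic cycles with rational coefficients as correspondences. We write $h(A)$ for the motive $h_1(A)$, and we say that it has weight one. The $w$-adic realization of $M$ is $M_w$. Here $\q_w$ stands for $\Frac W(k)$ if $w=p$. An algebraic class is a morphism $1\to M$. ``Frobenius'' always means a sufficiently divisible power of it.

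\begin{itemize}
\item[(T)] For abelian varieties over $k$ the Tate conjecture and the Hodge standard conjecture hold, and numerical equivalence is homological equivalence for every $w$ \cite{O1,Mi1,Mi2,Mi3}. So motives form a semisimple Tannakian category over $\q$, and the Frobenius invariants in $M_\ell$ are the algebraic classes tensored with $\q_\ell$.
\item[(R)] A Hodge class on an abelian variety over $\qb$ with good reduction specializes to one algebraic class, simultaneously for all $w$ \cite{O2}.
\end{itemize}

A polarization of $A$ defines the Lie algebra $\spp(h(A))$ in the category of motives. The trace form is non-degenerate on each of its submotives. Indeed, a projector $e$ onto the radical satisfies $e^te=0$, so $e=0$ by the Hodge standard conjecture. Hence Lie submotives of $\spp(h(A))$ are reductive.

\subsection{Families}
Let $A$ be an abelian scheme over a smooth connected variety. We write $\gm_w$ for the Lie algebra of its geometric monodromy group, which for $w=p$ is that of the overconvergent isocrystal.

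\begin{itemize}
\item[(Z)] A homomorphism between fibres of two abelian schemes which commutes with the $\ell$-adic monodromy algebra extends over a finite \'etale cover. This follows from the theorem of Zarhin and Mori \cite[XII]{MB}, and it holds over a normal base.
\item[(M)] The algebra $\gm_w$ is semisimple and its dimension is independent of $w$. Let $D$ be the endomorphism algebra of $A$ over a large finite \'etale cover. The primitive idempotents of $D\otimes\qb$ cut $h(A)_w$ into absolutely irreducible $\gm_w$-modules. See \cite[Theorem 1.2.1]{DA} and \cite{Pa}.
\end{itemize}

Let $Y$ be any variety, and let $M$ be a tensor construction on abelian schemes over $Y$ and constant motives. A family of elements $t_y\in(M_y)_w$ is \emph{flat} if it becomes a horizontal global section on some smooth variety which is proper and surjective over $Y$. On a connected $Y$ a flat family is determined by one member. An \emph{absolute class} is a family of algebraic classes which is flat for every $w$.

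If $Y$ is normal and connected, we define $\gm_w(Y)$ at $y$ by means of a point above $y$ on a smooth alteration. The choice does not matter. Indeed, we may take a Galois alteration \cite[Theorem 7.3]{dJ2}. By normality its group permutes the connected components of the fibre over $y$ transitively, and on each component the abelian scheme is constant. The orthogonal projectors onto $\gm_w(Y)$ form a flat family. For a curve $C\to Y$ we have $\gm_w(C)\subset\gm_w(Y)$.

\subsection{Coefficients}
The letter $E$ denotes a $CM$ field containing a fixed imaginary quadratic field in which $p$ splits, and $F$ is its maximal totally real subfield. An \emph{$E$-abelian scheme} is a polarized abelian scheme with an action of $E$ on which the Rosati involution is complex conjugation. Ranks, tensor products and duals of motives with $E$-action are taken over $E$. The dual of $h(A)$ is a Tate twist of $h(A)$ with the conjugate action.

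For $\sigma:E\to\qb_\ell$ we write $V_\sigma(A)$ for the $\sigma$-component of $h(A)_\ell$. At each prime $\gp|p$ of $E$ the slopes of $A$ lie in $[0,1]$. The \emph{width} of $A$ is the largest difference of two slopes at the same prime. It does not increase under specialization.

To \emph{enlarge $E$} is to pass to a $CM$ field $E'\supset E$. We then replace $A$ by $A\otimes_EE'$ with the trace polarization, and a Lie algebra $\gh$ of skew $E$-linear maps by $\gh\otimes_FF'$. This does not affect whether a tensor is algebraic. By enlarging $E$ we can
\begin{itemize}
\item split a semisimple $E$-algebra with positive involution, so that in particular $h(A)$ becomes a sum of motives of rank one;
\item split given reductive groups over the completions of $F$ at $\ell$;
\item make the local degrees at $p$ as divisible as we like.
\end{itemize}
A motive of rank one is determined by its weight and its slopes, by (T) and Kronecker's theorem.

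\section{Tensor products of abelian schemes}
\label{tensor}

\begin{lem}
\label{prod}
Let $B_1,\dots,B_m$ be $E$-abelian schemes over an irreducible variety $Y$, and let $\chi$ be a constant motive of rank one. Suppose that
$$M=\chi\otimes h(B_1)\otimes\dots\otimes h(B_m)$$
has weight one and that its generic slopes lie in $[0,1]$. After enlarging $E$, and replacing $Y$ by a smooth connected variety proper and surjective over it, the following hold.
\begin{enumerate}
\item There is an $E$-abelian scheme $T$ with an absolute isomorphism $h(T)\cong M$. Its polarization is the product of hermitian forms on the factors, which on $h(B_i)$ are the given ones.
\item Each $\det h(B_i)$ is absolutely isomorphic to a constant motive.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the primes $\gp$ of $E$ above one fixed $p$-adic prime of the imaginary quadratic field. Let $a_{i,1}\leq\dots\leq a_{i,n_i}$ be the generic slopes of $B_i$ at $\gp$, and let $b$ be the least slope of $M$. Then $b\geq0$ and $b+\sum_i(a_{i,n_i}-a_{i,1})\leq1$. After enlarging $E$ we can therefore choose subsets
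$$\Phi_0,\qquad\Phi_{i,1}\subset\dots\subset\Phi_{i,n_i}$$
of the set of embeddings $E_\gp\to\qb_p$, of densities $b$ and $a_{i,j}$, such that $\Phi_0$ and the sets $D_i=\Phi_{i,n_i}-\Phi_{i,1}$ are pairwise disjoint. Doing this for every such $\gp$ defines $CM$ types. Let $\Lambda_0$ and $\Lambda_{i,j}$ be abelian varieties over $\qb$ of these types. By the Shimura--Taniyama formula, $\chi$ is the reduction of $h(\Lambda_0)\otimes\bigotimes_ih(\Lambda_{i,1})^{-1}$.

Let $\Omega$ be an algebraic closure of $k(Y)$. Over $\Omega$ the group $B_i[\gp^\infty]$ is $E$-linearly isogenous to the reduction of $\prod_j\Lambda_{i,j}[\gp^\infty]$, since the slopes agree. The part at $\overline\gp$ is its dual. By the theorems of Serre--Tate and Grothendieck, $B_i$ lifts up to isogeny to an $E$-abelian scheme $\wt B_i$ with these $\gp$-divisible groups, over a finite extension $R$ of $W(\Omega)$. Identify an algebraic closure of $\Frac R$ with $\mathbb C$, and consider the polarized Hodge structure
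$$H_1(\Lambda_0)\otimes\bigotimes_i\bigl(H_1(\wt B_i)\otimes H_1(\Lambda_{i,1})^{-1}\bigr).$$
At an embedding which induces $\gp$, the $i$th bracket has type $(0,0)$ outside $D_i$, and types $(0,0)$ and $(-1,1)$ on $D_i$. The first factor has type $(-1,0)$ on $\Phi_0$ and $(0,-1)$ elsewhere. By disjointness only $(-1,0)$ and $(0,-1)$ occur. So this Hodge structure is $H_1(\wt T)$ for an $E$-abelian variety $\wt T$. Also $\det H_1(\wt B_i)\cong\bigotimes_jH_1(\Lambda_{i,j})$, as both have rank one and the same types.

These isomorphisms are absolute Hodge classes \cite{De2}. Take the point of a product of Siegel spaces with level structure which is defined by the $\wt B_i$ and $\wt T$. Let $\mathcal S$ be the normalization of its closure over $\z_{(p)}$, in a finite extension of its residue field over which everything is defined. The $\ell$-adic realizations of the isomorphisms extend over $\mathcal S$ by normality. Every $k$-point $s$ of $\mathcal S$ lifts to a $\qb$-point, where they are Hodge classes. By (R) they give algebraic classes at $s$.

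These classes are flat for $w=p$ as well (compare \cite[Appendix A]{KMS}). Let $t$ be one of the de Rham realizations. It is horizontal, and on the tube of $s$, which is connected, it is the section determined by the crystalline class at $s$. Pass to a strictly semistable alteration \cite{dJ2}, and let $Z$ be a component of its special fibre. Away from the other components, $t$ is a Frobenius invariant section of the convergent isocrystal. It extends to an overconvergent section on $Z$ \cite[\S5]{Ke}. The extension agrees with $t$ on the whole tube of $Z$, since this tube is connected. So it has the required value at every point of $Z$.

By the criterion of N\'eron--Ogg--Shafarevich, $\wt T$ has potentially good reduction over $R$. So we obtain an $\Omega$-point of $Y\times\mathcal S_k$. Let $Y'$ be the normalization of its closure in a finite extension over which the isogenies with the $B_i$ are defined. At a discrete valuation of $k(Y')$ with a centre on $Y$ the $B_i$ have good reduction. By the same criterion so does the reduction of $\wt T$, potentially. Hence $Y'\to Y$ is proper, and a smooth alteration of $Y'$ has the required properties.
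\end{proof}

Part (2) applies to any $E$-abelian scheme: take $m=1$ and $\chi=1$.

\begin{lem}
\label{fft}
Let $B$ be an $E$-abelian scheme over a connected variety, with $\det h(B)$ absolutely constant. Suppose either that $B$ has rank $2$, or that it has rank $3$ and carries an absolute non-degenerate symmetric pairing with values in a constant motive of rank one. Consider an algebraic class at one point, in a tensor construction on $h(B)$ and constant motives. If it is invariant under $\sll_2$, respectively $\mathfrak{so}_3$, then it extends to an absolute class.
\end{lem}
\begin{proof}
By classical invariant theory, the invariants are the image of a map from a constant motive, built from the determinant and the pairing. This map is absolute. By semisimplicity the given class is the image of an algebraic class of the constant motive.
\end{proof}

\section{Hecke orbits}
\label{hecke}

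\subsection{Thin sets}
Fix a symplectic $\q_\ell$-space $V$ and an identification $\q_\ell(1)=\q_\ell$. Let $\wt S$ classify polarized abelian schemes over $k$ up to $\ell$-power isogeny, with a symplectic isomorphism from $V$ to the rational Tate module. We fix the prime-to-$\ell$ part of the degree of the polarization. The group $\Sp(V)$ acts on $\wt S$. For small compact open $K$ the quotient $S_K$ is a quasi-projective Siegel moduli space.

Let $H\subset\Sp(V)$ be a closed subgroup, and let $U\subset H$ be a small compact open subgroup. We shrink $U$ whenever convenient. A subset of $\wt S$ is \emph{thin} (for $H$) if it lies in the image of an equivariant morphism from a $U$-torsor over a variety. Whether an orbit $\tilde xH$ is thin depends only on the polarized isogeny class of $\tilde x$, because isogenies of a given degree are parametrized by a scheme of finite type.

An \emph{$H$-variety} is a variety $Y$ with a $U$-torsor $\wt Y$, an extension of the $U$-action on $\wt Y$ to $H$, and an equivariant map $\wt Y\to\wt S$ such that $Y\to S_K$ is finite. Normalizations of $H$-varieties are $H$-varieties.

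Suppose that $u_1,\dots,u_r\in\End(V)$ are induced by endomorphisms at a point $\tilde y\in\wt Y$, and let $N$ be their centralizer in $H$. The locus in $\wt Y$ where fixed multiples of the $u_i$ are endomorphisms is an $N$-variety through $\tilde y$. Indeed, it is a $U\cap N$-torsor over a union of components of a scheme of endomorphisms of bounded degree, and that scheme is finite over $Y$. We call it the \emph{endomorphism locus} of the $u_i$.

Choose a decreasing sequence of compact open pro-$\ell$ groups $K_n$ with intersection $U$.

\begin{lem}
\label{closure}
Let $\Sigma$ be thin and $H$-stable, and let $\Sigma_n$ be the closure of its image in $S_{K_n}$. Then $\Sigma_{n+1}\to\Sigma_n$ is an isomorphism for large $n$. Hence the closure of $\Sigma$ is an $H$-variety.
\end{lem}
\begin{proof}
For the first claim we may replace $\Sigma$ by the image of a torsor over a variety $W$. The structure sheaves of the $\Sigma_n$ then form an ascending chain in the integral closure of $\mathcal O_{\Sigma_0}$ in $\mathcal O_W$, which is coherent. The second claim follows.
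\end{proof}

\subsection{An algebraization theorem}

\begin{thm}
\label{alg}
Let $X$ be a curve with a $U$-torsor $\wt X$ and an equivariant map $\wt X\to\wt S$. If $\tilde xH$ is thin for one point $\tilde x\in\wt X$, then $\wt XH$ is thin. Moreover $\wt X$ lifts to the normalization of the closure of $\wt XH$.
\end{thm}
\begin{proof}
Let $x\in X$ be the image of $\tilde x$, and let $W_n\subset S_{K_n}$ be the closure of the image of $\tilde xH$. By lemma~\ref{closure} we may assume that $W_n\to W=W_0$ is an isomorphism for all $n$. So we have compatible sections over $W$ of the \'etale covers $S_{K_n}\to S_{K_0}$.

For $g\in H$, each component $C$ of $\wt Xg/(U\cap g^{-1}Ug)$ is a finite \'etale cover of $X$ which maps compatibly to all $S_{K_n}$. We call these curves the translates. They have two properties. First, \emph{all} points of $C$ over $x$ map into $W_n$. Second, the degree of the Hodge line bundle of the semi-abelian extension over the completion of $C$ is $d\cdot\deg(C/X)$. Here $d$ is a constant, because $\ell$-power isogenies are \'etale.

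Let $Z\subset S_{K_0}$ be closed and irreducible, of dimension $r$. We claim that there is a proper closed subset of $Z$ such that the translates lying in $Z$, but not in this subset, are covered by one thin set. The first assertion then follows by noetherian induction.

If $Z\subset W$, these translates lie in the section over $W$, since they meet it. So assume $Z\not\subset W$. Choose a smooth projective variety $Z'$ with an open subset which is an alteration of $Z$, such that
\begin{itemize}
\item the abelian scheme extends to a semi-abelian scheme on $Z'$;
\item the ideal of $W$ pulls back to that of a divisor $\sum a_iD_i$ on the open subset;
\item the closures of the $D_i$, again called $D_i$, form a strict normal crossings divisor together with the boundary.
\end{itemize}
This is possible by \cite{dJ2} and \cite{FC}. The Hodge line bundle $\omega$ on $Z'$ is nef and big \cite[V.2]{FC}.

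Let $Z'_n$ be the normalization of $Z'$ in the pull-back of $S_{K_n}$. It is tamely ramified along the boundary, because $K_0$ is pro-$\ell$. By Abhyankar's lemma the inverse image of $D_i$ in $Z'_n$ is normal. So the closure of the section over $D_i$ is a connected component of this inverse image. It is a Cartier divisor, isomorphic to $D_i$ and with the same normal bundle. Let $Z'_{n,i}$ be the component of $Z'_n$ which contains it.

Outside a proper closed subset of $Z$, every translate has a finite cover $C'$ which maps to $Z'$ and does not lie in any $D_i$. It meets some $D_i$ at a point over $x$. It then lies on $Z'_{n,i}$ for all $n$.

Fix $i$. If the degree of $Z'_{n,i}$ over $Z'$ is bounded, this tower is eventually constant. It then defines a thin set containing the translates on it.

Suppose that the degree is unbounded, and fix an integer $c>d\cdot\max a_j$. Consider the sections of $\omega^m$ on $Z'_{n,i}$ which vanish to order $cm$ along the sections over those $D_j$ which lie on this component. The number of conditions is at most
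$$\sum_j\ \sum_{0\leq e<cm}h^0\bigl(D_j,\omega^m(-eD_j)\bigr)\leq c'm^r,$$
with $c'$ \emph{independent of $n$}. On the other hand
$$h^0(Z'_{n,i},\omega^m)\sim\deg(Z'_{n,i}/Z')\,(\omega^r)\,m^r/r!\qquad(m\to\infty).$$
So for suitable $n$ and $m$ there is such a section $f\neq0$.

On a curve $C'$ as above, the orders of the ideal of $W$ at the points over $x$ add up to at least $\deg(C'/X)$. Hence $f$ has at least $cm\deg(C'/X)/\max a_j$ zeros on $C'$. This exceeds the degree $md\deg(C'/X)$ of $\omega^m$, so $f$ vanishes on $C'$. Thus all translates on this tower lie in a proper closed subset of $Z$. As there are finitely many $i$, the claim is proved.

Finally, the non-normal locus of the closure of $\wt XH$ is closed, $H$-stable and nowhere dense. So it does not contain $\wt X$, and $\wt X$ lifts.
\end{proof}

\subsection{Finite orbits}
From now on all abelian schemes are $E$-abelian schemes, and our groups commute with $E$. Let $\gh$ be a semisimple $F\otimes\q_\ell$-Lie algebra of skew $E$-linear endomorphisms of $V$. We always take $E$ so large that $\gh$ is split. We write $H$ for the image in $\Sp(V)$ of the points of the simply connected group. It is generated by unipotent one-parameter subgroups.

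If $\gh$ is spanned by endomorphisms of the abelian variety at $\tilde y$, then $\tilde yH$ is thin. Indeed, these endomorphisms are the Lie algebra of a $\q$-group which is compact over $\mathbb R$. Its $\z[1/\ell]$-points are cocompact in its $\q_\ell$-points, so $\tilde yH$ is a finite union of $U$-orbits.

The next lemma is Tate's argument, in the form used in \cite[\S2.1]{Ki}.

\begin{lem}
\label{tate}
Let $\tilde y$ be a point of an $H$-variety whose Frobenius $\pi$ normalizes $\gh$. Suppose that the centralizer $\gh^\pi$ is split. Then the stabilizer $\Gamma$ of $\tilde y$ is cocompact in $H^\pi$, and $\gh^\pi$ is spanned by endomorphisms of $A_y$.
\end{lem}
\begin{proof}
At the points $\tilde yg$ with $g\in H^\pi$, Frobenius acts on $V$ by the same element $\pi$. So their images in $S_K$ are defined over one finite field. Hence they lie in finitely many $U$-orbits, which gives cocompactness.

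The elements of $\Gamma$ are unitary self-isogenies of $A_y$. Their Zariski closure over $F$ is compact at the real places, hence reductive. Over each completion of $F$ at $\ell$ it is a cocompact subgroup of a split group, so it contains a Borel subgroup. Therefore its Lie algebra spans $\gh^\pi$.
\end{proof}

We say that a curve \emph{joins} two points of $\wt Y$ if it maps to $Y$ and one connected component of the pulled back torsor passes through both.

\begin{lem}
\label{finite}
Let $Y$ be an $N$-variety, let $L$ be a closed normal subgroup of $N$ generated by unipotent one-parameter subgroups, and let $\tilde y\in\wt Y$. Assume one of the following:
\begin{enumerate}
\item[(i)] the abelian scheme on $Y$ is isogenous to a product of $E$-abelian schemes, each stable under $N$ and of width $<1$ at $y$;
\item[(ii)] for every $\sigma$, the derived algebra of $\Lie N$ acts on $V_\sigma$ through $\sll_2$ or trivially.
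\end{enumerate}
Then some curve joins $\tilde y$ to a point whose Frobenius commutes with $L$. The generic slopes on this curve are those at $y$, also for each factor in \textup{(i)}.
\end{lem}
\begin{proof}
Let $Z\subset Y$ be the closure of the image of $\tilde yL$. Its inverse image in $\wt Y$ is $L$-stable, as $U$ normalizes $L$. On each component of $Z$ the generic slopes are those at $y$. Let $Z_0\subset Z$ be minimal among the non-empty closed subsets with $L$-stable inverse image. On $Z_0$ the Newton polygon is constant. So is the Ekedahl--Oort type of the principally polarized abelian scheme $(A\times A^\vee)^4$.

We show that $Z_0$ is complete. Otherwise there is a curve $C$, finite over $Z_0$, on which $A$ degenerates semistably at some missing point. An $E$-abelian scheme which degenerates has generic slopes $0$ and $1$ at every $\gp$. This excludes (i).

In case (ii), enlarge $E$ and pass to a cover of $C$, so that $A$ splits into factors with all $V_\sigma$ absolutely irreducible under monodromy. Let $B$ be a factor which degenerates. At a bad point the monodromy operator on $V_\sigma(B)$ is non-zero and has square zero. Since the monodromy algebra is $\sll_2$, the rank of $B$ is $2$. So every bad fibre of $B$ is a torus, and $B$ is generically ordinary. Its Newton polygon is constant on $C$, so its Hasse invariant has no zero on the complete curve. Then its Hodge bundle has degree zero, which is impossible for a degenerating family.

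Ekedahl--Oort strata are quasi-affine \cite{Oo}. So the complete variety $Z_0$ is finite. Let $\pi$ be the Frobenius at a point above $Z_0$. The $L$-orbit of this point lies in finitely many $U$-orbits, so the conjugates $g^{-1}\pi g$ with $g\in L$ are bounded. Hence $\pi$ commutes with the unipotent subgroups of $L$, and so with $L$.

Take a component of $Z$ which meets $Z_0$, and in it a curve through a point of $Z_0$ and a point of the orbit of $\tilde y$. A translate of this curve has the required properties.
\end{proof}

\begin{lem}
\label{basic}
Let $Y$ be a normal $H$-variety, and let $\tilde y$ be a point whose Frobenius commutes with $H$. Put $\gi=\gh\cap\End^0(A_y)$. Then there is an $F$-stable ideal $\gn\subset\gi$ such that $\gm_w(Y)=\gn\otimes\q_w$ at $y$ for every $w$.
\end{lem}
\begin{proof}
By lemma~\ref{tate} we have $\gi\otimes\q_\ell=\gh$, and the stabilizer $\Gamma$ of $\tilde y$ is a cocompact lattice in $H$. By Borel's density theorem, its Zariski closure over $\q$ has Lie algebra $\gi$.

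An element $\gamma\in\Gamma$ gives an isomorphism between two pointed finite \'etale covers of $Y$. It also gives an isogeny between the pulled back abelian schemes, which is $\gamma$ at the base point. So $\gamma$ normalizes $\gm_w=\gm_w(Y)$. Hence $\gi\otimes\q_w$ normalizes $\gm_w$ for every $w$.

In particular $\gh=\gm_\ell\oplus\mathfrak c$ is a sum of ideals. Let $D$ be as in (M). The ideal $\mathfrak c$ commutes with $\gm_\ell$ and with Frobenius, so it lies in $D\otimes\q_\ell$. Therefore the centralizer $\gn$ of $D$ in $\gi$ satisfies $\gn\otimes\q_\ell=\gm_\ell$. It is an ideal of a semisimple $F$-Lie algebra, hence $F$-stable.

Since $\gm_w$ is semisimple, each element of $\gn\otimes\q_w$ is uniquely the sum of an element of $\gm_w$ and an element $c$ which commutes with $\gm_w$. This $c$ also commutes with $D$. By (M) it is scalar on each irreducible piece. So $c$ defines a homomorphism from $\gn\otimes\q_w$ to an abelian Lie algebra, and it vanishes. Thus $\gn\otimes\q_w\subset\gm_w$, and the dimensions agree by (M).
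\end{proof}

\begin{cor}
\label{basiccor}
Let $A$ be an $E$-abelian scheme over a curve $C$, and let $y\in C$. Let $\gg$ be a semisimple $F$-Lie algebra of skew $E$-linear endomorphisms of $A_y$. If $\gm_\ell(C)\subset\gg\otimes\q_\ell$, then $\gm_w(C)\subset\gg\otimes\q_w$ for every $w$.
\end{cor}
\begin{proof}
Enlarge $E$ and take $\gh=\gg\otimes\q_\ell$. The orbit $\tilde yH$ is thin. By theorem~\ref{alg}, a cover of $C$ maps to a normal $H$-variety. Now apply lemma~\ref{basic}.
\end{proof}

\section{Lowering the slopes}
\label{lower}

\subsection{Moves}
A \emph{pair} $(A,\gh)$ consists of an $E$-abelian variety over $k$ and an algebra $\gh\subset\End(h(A)_\ell)$ as above, normalized by Frobenius. We require that $A$ be isogenous to a product of $\gh$-stable $E$-abelian varieties $A_i$ such that all $V_\sigma(A_i)$ are irreducible under $\gh$. The pair is \emph{narrow} if every $A_i$ has width at most $1/2$. It is \emph{motivic} if $\gh$ is the realization of a Lie submotive.

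For a motivic $\gh$ the decomposition exists after enlarging $E$. Indeed, split the commutant of $\gh$ in $\End_E^0(A)$. By (T) the resulting pieces are irreducible under $\gh$ and Frobenius together, and Frobenius acts on $\gh$ by an inner automorphism.

If $A$ is a fibre of a family over a normal connected variety with $\gm_\ell\subset\gh$, then parallel transport makes every other fibre into a pair. The decomposition extends by (Z).

A \emph{marking} of $(A,\gh)$ is an $F$-subspace $\gt\subset\gh\cap\End^0(A)$ which spans a Cartan subalgebra of $\gh$ and has its eigenvalues in $E$. If $\gh^\pi$ is spanned by endomorphisms, a marking exists after enlarging $E$. Fix one embedding $\sigma$, and extend it to $\qb$. Let $\alpha$ be a root of the component $\gh_\sigma$. It is an $F$-linear form on $\gt$ with purely imaginary values, so its kernel $\gz$ is a hyperplane. Let $\gl$ be the derived algebra of the centralizer of $\gz$ in $\gh$. Each component of $\gl$ is $\sll_2$ or zero, and $\gl_\sigma=\sll_2$.

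An \emph{$\alpha$-move} is a family over a curve, with $\gm_\ell\subset\gl$, from $A$ to a fibre $A'$ whose Frobenius commutes with $\gl$.

\begin{lem}
\label{walk}
Let $\mathcal C$ be a class of pairs, closed under enlarging $E$. Suppose that for each member the following hold after enlarging $E$:
\begin{enumerate}
\item[(a)] $\gh^\pi$ is spanned by endomorphisms;
\item[(b)] for any given marking and root $\alpha$, there is an $\alpha$-move to a member of $\mathcal C$.
\end{enumerate}
Then, after enlarging $E$, every member is joined to a narrow member by finitely many moves. At the end of each move, $\gl$ is spanned by a three-dimensional $F$-Lie algebra of endomorphisms.
\end{lem}
\begin{proof}
Consider an $\alpha$-move from $A$ to $A'$. By (Z) the space $\gz$ consists of endomorphisms of $A'$. By (a), the derived algebra of its centralizer in $\gh\cap\End^0(A')$ spans $\gl$, which gives the last assertion. A non-zero element of this algebra and $\gz$ span a marking of $A'$, after enlarging $E$. In the $\sigma$-component it is conjugate to the transport of $\gt$ by an inner automorphism of $\gl_\sigma$. This identifies the two root systems.

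Let $v$ be a $p$-adic valuation of $\qb$, normalized so that the valuations of Frobenius eigenvalues are slopes. There is a vector $\nu_v$ in the rational span of the coroots such that $\langle\beta,\nu_v\rangle$ is the slope of the root space of $\beta$. Only finitely many vectors $\nu_v$ occur.

After the move we have $\langle\alpha,\nu'_v\rangle=0$. For $\beta\neq\pm\alpha$, the root spaces in the $\alpha$-string through $\beta$ span a local system with geometrically trivial determinant. So $\langle\beta+s_\alpha\beta,\nu_v\rangle$ does not change. Therefore
$$\nu'_v=\nu_v-\tfrac12\langle\alpha,\nu_v\rangle\alpha^\vee$$
is the orthogonal projection of $\nu_v$ to the wall of $\alpha$.

Let $\alpha$ run cyclically through the simple roots. The product of their projections has norm $<1$, so all $\nu_v$ tend to zero. The differences of slopes of $A_i$ are the values on the $\nu_v$ of differences of weights of the fixed irreducible representation $V_\sigma(A_i)$. Hence the pair eventually becomes narrow.
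\end{proof}

\subsection{Motivic pairs}

\begin{lem}
\label{motmove}
The class of motivic pairs satisfies \textup{(a)} and \textup{(b)}.
\end{lem}
\begin{proof}
Condition (a) is (T). For (b), note that $\gl$ is a submotive, and that $\gl\otimes_FE$ is the sum of $E\alpha^\vee$ and two root motives of rank one. After enlarging $E$, the motive $h(A)$ is a sum of $\alpha$-strings of motives of rank one.

Choose a string of length $j+1\geq2$, and let $B$ be the product of the abelian varieties which give its two lowest lines. The raising operator identifies $\gl\otimes_FE$ with $\sll(h(B))$. Give the lowest line the induced polarization, and the next line $1/j$ times the induced polarization. Then $\gl$ becomes $\su(B)$. There is an $\gl$-equivariant isomorphism
$$h(A)\cong\bigoplus_s\chi_s\otimes\Sym^{j_s}h(B)$$
with motives $\chi_s$ of rank one.

Apply lemma~\ref{finite}(ii) to the endomorphism locus of $E$, with $N$ the unitary group of $B$ and $L$ its special unitary group. This extends $B$ over a curve, with unchanged generic slopes, to a fibre $B'$ with scalar Frobenius. The generic slopes of $\chi_s\otimes h(B)^{\otimes j_s}$ are slopes of $A$. So lemma~\ref{prod} realizes these tensor products by abelian schemes over a cover of the curve. By (Z) the symmetrizers are endomorphisms. The product of their images extends $A$.

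This family has $\gm_\ell\subset\gl$, so the polarization of $A$ extends by (Z). It is an $\alpha$-move. The orthogonal projector onto $\gh\otimes_FE$ is algebraic and $\gl$-invariant at the starting point. By lemma~\ref{fft} it is algebraic at the end point too.
\end{proof}

\begin{thm}
\label{thin}
Let $(A,\gh)$ be a motivic pair, and let $\tilde x$ be a corresponding point of $\wt S$. After enlarging $E$, the orbit $\tilde xH$ is thin.
\end{thm}
\begin{proof}
By theorem~\ref{alg}, thinness passes from one end of a move to the other. By lemmas~\ref{walk} and~\ref{motmove} we may therefore assume that the pair is narrow.

Put $\gg=\bigoplus_i\su(A_i)$, and let $G$ be the corresponding group. Apply lemma~\ref{finite}(i) to the endomorphism locus of $E$ and of the projectors onto the $A_i$, with $L=G$. This gives a curve from $A$ to a fibre $A'$ at which every $A_i'$ has scalar Frobenius.

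Let $\psi$ be a motive of rank one and weight one with all slopes $1/2$. Since the widths are at most $1/2$, lemma~\ref{prod} gives an abelian scheme $T$ on a cover of the curve, with
\begin{equation}
\label{adj}
h(T)\cong\psi\otimes\bigoplus_i\End_E(h(A_i)).
\end{equation}
The group $G$ acts on the Tate module of $A\times T$ and preserves its polarization. The monodromy algebra lies in $\gg$. At $A'\times T'$ the algebra $\gg$ is spanned by endomorphisms, so the $G$-orbit of this point is thin. By theorem~\ref{alg}, the starting point lies on a $G$-variety.

At the starting point, the orthogonal projector onto $\psi\otimes(\gh\otimes_FE)$ is an endomorphism of $T$. Take the endomorphism locus of this projector and of the projector onto $A$. It is an $N$-variety, where $N$ is the normalizer of $\gh$ in $G$. The $V_\sigma(A_i)$ are irreducible, so the centralizer of $\gh$ in $\gg$ is zero. Hence $\Lie N=\gh$, and $H$ is open in $N$. Forgetting $T$, we see that $\tilde xH$ is thin.
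\end{proof}

\subsection{Families of type $A_1$}
The next lemma lets us travel along a move in the opposite direction, without knowing how the move was constructed.

\begin{lem}
\label{back}
Let $A$ be an $E$-abelian scheme over a curve $C$, and let $y\in C$. Let $\gl$ be a three-dimensional simple $F$-Lie algebra of skew $E$-linear endomorphisms of $A_y$, with $\gm_\ell\subset\gl\otimes\q_\ell$. Then every $\gl$-invariant algebraic class in a tensor construction on $h(A_y)$ over $E$ extends to an absolute class on a finite cover of $C$.
\end{lem}
\begin{proof}
Enlarge $E$ so that $\gl\otimes_FE=\sll_2(E)$ and
$$h(A_y)=\bigoplus_s\Sym^{j_s}(E^2)\otimes\chi_s,$$
where the $\chi_s$ are motives of $E$-abelian varieties of rank one. By corollary~\ref{basiccor} we have $\gm_p\subset\gl\otimes\q_p$. Pass to a cover on which the $\ell$-adic and the crystalline monodromy groups are connected. By (Z) the decomposition extends to a decomposition $A=\prod_sA_s$.

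If some $j_s$ is odd, put $e=1$ and call one such index $0$. Otherwise put $e=2$ and choose the index $0$ with $j_0>0$. Let $B_y$ be the abelian variety with
$$h(B_y)=\Sym^e(E^2)\otimes\chi_0,$$
and give it an $\gl$-invariant polarization. This motive is an equivariant direct summand of $h(A_{0,y})\otimes\End_E(h(A_{0,y}))$. The projector is horizontal, so it cuts out an $F$-isocrystal $\mathcal B$ on $C$ with fibre $h(B_y)_p$. All $\gl$-equivariant algebraic maps between tensor constructions on $A_y$ and $B_y$ extend to maps of $F$-isocrystals.

In particular the isocrystal of $A_s$ is a direct summand of
$$M_s=\chi_s\otimes(\mathcal B\otimes\chi_0^{-1})^{\otimes j_s/e}.$$
It is the summand of highest weight, so the two have the same least and greatest slopes. Hence the slopes of $M_s$ lie in $[0,1]$. So do those of $\mathcal B$, because $e\leq j_0$.

An $F$-isocrystal on a curve with slopes in $[0,1]$ comes from a Dieudonn\'e crystal \cite[Lemma 5.8]{KP}. Over $R=k[[u]]$, the completed local ring of $C$ at $y$, Dieudonn\'e crystals are equivalent to Barsotti--Tate groups \cite{dJ1}. By Serre--Tate and Grothendieck we obtain an $E$-abelian scheme $B$ over $R$, with special fibre isogenous to $B_y$ and with isocrystal $\mathcal B$.

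The $E$-abelian scheme $B$ is pulled back from an irreducible variety $Y$, finite over the product of $C$ and a Siegel space, along a dominant map $\Spec R\to Y$. Here and below we allow finite extensions of $R$. Apply lemma~\ref{prod} on $Y$. It makes $\det h(B)$ absolutely constant, and it gives abelian schemes $T_s$ with
$$h(T_s)\cong\chi_s\otimes(h(B)\otimes\chi_0^{-1})^{\otimes j_s/e}.$$
If $e=2$, it also gives an abelian scheme $B^*$ with $h(B^*)\cong h(B)^\vee\otimes\chi_0^2$. Lift $\Spec R$ to the new base.

At the closed point of $\Spec R$ we have the equivariant inclusions and projections between $A_s$ and $T_s$. If $e=2$ we also have the isogeny $B\to B^*$ given by the invariant quadratic form. Their crystalline realizations extend over $R$. By \cite{dJ1} and Serre--Tate, the homomorphisms themselves lift to $R$. Replace $Y$ by the normalization of the closure of the image of $\Spec R$, in a finite extension over which they are all defined.

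The new $Y$ is proper over $C$. Indeed, consider a discrete valuation of $k(Y)$ with a centre on $C$. The monodromy operator of $B$ preserves the determinant and, if $e=2$, the pairing. So it lies in $\gl\otimes\q_\ell$. It acts trivially on the Tate module of $A_0$, on which $\gl$ is faithful. So it is zero, and $B$ has potentially good reduction.

On $Y$, the motive $h(A)$ is an absolute direct summand of a tensor construction on $h(B)$, equivariantly at our point above $y$. By lemma~\ref{fft} the given class extends to an absolute class on $Y$. Finally, restrict to a curve in $Y$ through this point which is finite over $C$.
\end{proof}

\section{The deformation theorem}
\label{main}

In this section $A$ is a polarized abelian scheme, without a given action of $E$.

\begin{lem}
\label{special}
Let $A$ be defined over a curve $X$, and let $x,y\in X$. Let $\gh\subset\spp(h(A_x))$ be a semisimple Lie submotive with $\gm_\ell(X)\subset\gh_\ell$. For a suitable field $E$ there is a map from a finite cover of $X$ to a normal connected variety $Y$, over which $A\otimes E$ extends, with the following properties.
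\begin{enumerate}
\item $\gm_\ell(Y)$ is an $F$-stable ideal of $\gh_\ell\otimes F$.
\item At chosen points above $x$ and $y$, the algebras $\gm_w(Y)$ for all $w$ are the realizations of one Lie submotive.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H$ be the group attached to $\gh_\ell\otimes F$. By theorem~\ref{thin}, every $E$ can be enlarged so that the $H$-orbit of $A_x\otimes E$ is thin. We use only such fields. By theorem~\ref{alg}, the normalization $\wt Y_E$ of the closure of $\wt XH$ is an $H$-variety, and $\wt X$ lifts to it.

For $E\subset E'$ the map $\wt Y_E\to\wt Y_{E'}$ is defined. Indeed, the translates of $\wt X$ are dense in $\wt Y_E$, and none of them maps into the non-normal locus of the larger closure. So points and curves can be carried along when we enlarge $E$.

Fix a connected component of $\wt X$. Let $\mathcal C$ be the class of pairs which, after enlarging $E$, are given by points on the corresponding component of $\wt Y_E$. Condition (a) of lemma~\ref{walk} holds by lemma~\ref{tate}. For (b), apply lemma~\ref{finite}(ii) to the endomorphism locus of $\gz$, with $L$ the group attached to $\gl$. The resulting curve lies in $\wt Y_E$. Its monodromy algebra is semisimple and centralizes $\gz$, so it lies in $\gl$.

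Thus both $x$ and $y$ are joined to narrow points by moves \emph{inside} $\wt Y_E$. We now fix $E$, and we let $Y$ be the relevant component of $Y_E$. It is enough to treat $y$. Let $y_1$ be the narrow point to which it is joined.

Apply lemma~\ref{finite}(i), with $L=H$, to the endomorphism locus of the projectors onto the factors $A_i$. We obtain a curve $C$ joining $y_1$ to a point $y_2$ whose Frobenius commutes with $H$. Lemma~\ref{basic} at $y_2$ proves (1). It also shows that every $\gm_w(Y)$ is $F$-stable.

Let $q_w$ be the orthogonal projector of $\End_E(h(A\otimes E)_w)$ onto $\gm_w(Y)\otimes_FE$. For each $w$ this is a flat family on $Y$. Call a point \emph{good} if the $q_w$ at this point are the realizations of one algebraic class. By lemma~\ref{basic}, $y_2$ is good.

On a cover of $C$, lemma~\ref{prod} gives an abelian scheme $T$ as in \eqref{adj}. The class $q$ at $y_2$ is an endomorphism of $T_{y_2}$ which commutes with monodromy. By (Z) it extends, and it defines an absolute class. This class equals $q_w$ for every $w$, since flat families are determined by one member. So $y_1$ is good.

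Now consider one of the moves, and suppose that its end point is good. There $\gl$ is spanned by endomorphisms, by lemma~\ref{walk}. The class $q$ is $\gl$-invariant, by (1). By lemma~\ref{back} it extends to an absolute class along the move, so the starting point is good. By induction $y$ is good. The skew part of the image of $q$ is the required Lie submotive.
\end{proof}

Let $A$ be defined over a normal connected variety $X$. For $x\in X$, let $\mt(x,\ell)$ be the smallest Lie submotive of $\spp(h(A_x))$ whose $\ell$-adic realization contains $\gm_\ell(X)$. It is reductive, and it equals its derived algebra by minimality. So it is semisimple.

\begin{thm}
\label{mt}
The Lie submotive $\mt(x)=\mt(x,\ell)$ is independent of $\ell$. For every prime $w$, including $p$, its realization contains $\gm_w(X)$. The orthogonal projectors onto the $\mt(x)$, for $x\in X$, form an absolute class.
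\end{thm}
\begin{proof}
Let $x,y\in X$. On a smooth quasi-projective alteration of $X$, any two points lie on a curve with the same $\ell$-adic monodromy \cite[\S2]{Dr}. By (M) this curve has the same $\gm_w$ for every $w$. So we may assume that $X$ is a curve.

Apply lemma~\ref{special} to $\gh=\mt(x,\ell)$. Let $\gn_x$ and $\gn_y$ be the submotives which realize the $\gm_w(Y)$. The intersection $\gn_x\cap\spp(h(A_x))$ is a Lie submotive which contains $\gm_\ell(X)$, so it contains $\gh$. As $\gn_x$ is $F$-stable and lies in $\gh\otimes F$, we get
\begin{equation}
\label{full}
\gn_x=\gh\otimes F.
\end{equation}
Hence $\gm_w(X)\subset\gm_w(Y)\cap\spp(h(A_x))_w=\gh_w$ for all $w$. In particular $\mt(x,\ell')\subset\mt(x,\ell)$ for every $\ell'\neq p$, and equality holds by symmetry.

For each $w$, the algebras $\gm_w(Y)\cap\spp(h(A))_w$ form a flat family on a cover of $X$. At $x$ this family realizes $\mt(x)$. At $y$ it realizes the Lie submotive $\gn_y\cap\spp(h(A_y))$, which contains $\mt(y)$. So $\dim\mt(y)\leq\dim\mt(x)$. By symmetry the dimensions are equal. Hence the flat family through $\mt(x)_w$ realizes $\mt(y)$ at every point above $y$.
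\end{proof}

\begin{thm}
\label{B}
Let $A$ be an abelian scheme over a normal connected variety $X$. Let $z$ be an algebraic cycle with rational coefficients on $A_x$ which is $\ell$-horizontal for one prime $\ell\neq p$.
\begin{enumerate}
\item The cycle $z$ is $w$-horizontal for every prime $w$.
\item For $y\in X$, every $\ell$-adic parallel transport of the class of $z$ to $A_y$ has the form $\sum_ia_i[z_i]$. Here the $z_i$ are cycles on $A_y$ which are $w$-horizontal for every $w$, and the $a_i\in\q_\ell$ are algebraic over $\q$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose a polarization, which exists since $X$ is normal. The annihilator of $z$ in $\spp(h(A_x))$ is a Lie submotive which contains $\gm_\ell$. So it contains $\mt(x)$, and (1) follows from theorem~\ref{mt}.

For (2), pass to a finite \'etale cover on which the class of $z$ extends to a global section $\xi$. The class $\xi_y$ is fixed by Frobenius, since $\xi_x$ is. It is killed by $\mt(y)$, by theorem~\ref{mt}. By (T) it is a $\q_\ell$-combination of linearly independent algebraic classes $[z_i]$ killed by $\mt(y)$. These are horizontal for every $w$. It remains to show that the coefficients are algebraic.

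Choose $E$ so that $A_x\otimes E$ is a product of factors $A_i$ with $V_\sigma(A_i)$ irreducible under $\mt(x)$. By (Z) and lemma~\ref{prod}(2), there is a curve over $X$, through points above $x$ and $y$, on which the $A_i$ extend and their determinants are absolutely constant.

The Tannakian category generated by the finitely many motives in use has a fibre functor over $\qb$. Over $\qb_\ell$ it is isomorphic to the $\ell$-adic realization. So the realizations acquire $\qb$-structures which are compatible with morphisms and tensor products. Algebraic classes are rational for these structures.

Let $P$ be the variety of isomorphisms $\bigoplus_iV_\sigma(A_{i,x})\to\bigoplus_iV_\sigma(A_{i,y})$ which respect the decomposition, carry $\mt(x)$ to $\mt(y)$, and induce the absolute isomorphisms on the determinants. It is defined over $\qb$, and it contains the parallel transport $c$ along the curve. By Schur's lemma it is a torsor under a group whose identity component $G$ has Lie algebra $\mt(x)$.

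The component $cG$ of $P$ has a $\qb$-point $g$. Since $G$ fixes $\xi_x$, the class $\xi_y=c\,\xi_x=g\,\xi_x$ is rational over $\qb$. Hence so are its coefficients with respect to the $[z_i]$.
\end{proof}

\begin{rem}
The variety $Y$ of lemma~\ref{special} is a component of a family stable under Hecke operators. By \eqref{full}, its monodromy algebra is $\mt\otimes F$ in every realization. So after tensoring with a $CM$ field and passing to a finite cover, every abelian scheme over a curve is pulled back from a family whose monodromy is the full Mumford--Tate algebra. This is the counterpart in characteristic $p$ of the smallest Shimura variety containing a given curve.
\end{rem}

\end{document}
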